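\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\alph{enumi})}}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}[1]{\frac{\partial}{\partial #1}}

\begin{document}

\title{Poincar\'e's problem for curves is undecidable in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The subject of this paper is the degree of the algebraic curves that a polynomial vector field leaves invariant. We show that, from dimension six on, no algorithm decides whether such a curve exists and no computable function of the vector field bounds its degree.

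The question goes back to Poincar\'e \cite{P}. He wanted a procedure for recognizing algebraically integrable vector fields in the plane, and he saw that a bound on the degree of the solutions would provide one. The search for such a bound, in the plane or in $\PP^n$, is now called Poincar\'e's problem. In the plane, the degree of the vector field suffices if the curve is nodal \cite{CL} or avoids the dicritical singularities \cite{C}. In $\PP^n$ there are bounds for nodal complete intersections \cite{CCF} and nodal arithmetically Cohen--Macaulay curves \cite{E}, as well as inequalities involving the genus and the singularities \cite{S,EK}. Chardin, Hassanzadeh, Polini, Simis, and Ulrich \cite{CHPSU} extended many of these through the module of derivations. For instance, a vector field of degree $m$ that is tangent to a smooth curve, and does not vanish along it, satisfies $m\ge a(R)+2$, where $a(R)$ is the $a$-invariant of the coordinate ring. This bounds the degree of the curve if $R$ is Cohen--Macaulay, but it says nothing about rational curves.

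In general the degree of the vector field is not enough, and neither is the analytic type of its singularities \cite{LN}. Later work has therefore let the bound depend on further data, such as the genus \cite{Per,PS}. The weakest form of the problem lets the bound depend on all the coefficients of the vector field and asks only that it be computable. This is all that a decision procedure requires. We prove that even this form has a negative answer.

Call an irreducible algebraic curve a \emph{leaf} of a vector field if it is invariant and does not lie in the singular locus. Our main result, Theorem~\ref{main}, attaches to every recursively enumerable set $S\subset\N$ and every $n\ge6$ a vector field $\eta_t$ on $\PP^n$. It has fixed degree, its coefficients lie in $\Z[t]$, and
\begin{equation}\label{intro1}
\eta_{2^j}\ \text{has a leaf}\quad\Longleftrightarrow\quad j\in S .
\end{equation}
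For each $j$ the leaves are rational curves of bounded degree, so a bound of the kind Poincar\'e asked for does exist. However, every leaf $\mathcal C$ satisfies
\begin{equation}\label{intro2}
\deg\mathcal C\ \ge\ 2^{T(j)},
\end{equation}
where $T(j)$ is the running time on input $j$ of a machine that accepts $S$. If $n\ge7$, the vector fields can be taken to be foliations, that is, to have no divisor of zeros. If $n\ge8$, we can arrange in addition that there is at most one leaf and that it is smooth. Thus the degree of \emph{the only} invariant curve of a foliation cannot be estimated effectively, even when that curve is smooth and rational (Corollary~\ref{nobound}). We also deduce that the existence of an algebraic, or a rational, solution is undecidable for systems of five first order differential equations (Corollary~\ref{undec}).

Undecidable questions about differential equations are classical, see \cite{DL}. The one closest to ours rests on an observation attributed to J.-A.~Weil (see \cite{B}). The equation
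\[
u'/u=P(a_1,\dots,a_k)+\sum_{i=1}^k\frac{a_i}{x-i}
\]
has a nonzero rational solution exactly when $(a_1,\dots,a_k)$ is an integral zero of $P$. If the $a_i$ are treated as unknown constants, Hilbert's tenth problem in $k$ unknowns becomes a question about rational solutions in dimension $k+2$. The recent five unknowns theorem of Sun and Xie (quoted in \cite{Sun}) then gives dimension seven, and the negative solution of Hilbert's tenth problem over $\Q$ announced in \cite{OAI} gives a version for algebraic solutions in higher dimension. We borrow the idea of imposing arithmetic conditions through residues. But that argument yields neither a unique curve nor curves of bounded degree. For this it would need finite-fold Diophantine representations, which to our knowledge are not available. Our proof does not use Hilbert's tenth problem.

The proof has two ingredients. In Section~\ref{arith} we express halting as the integrality of a single generalized binomial coefficient in two unknowns, with at most one solution (Theorem~\ref{binom}). The bit masks used there come from Jones and Matiyasevich \cite{JM}, and the packing of many unknowns into one comes from the nine unknowns theorem \cite{J}. Solutions that are unique but not effectively bounded first appeared in Matiyasevich's work on exponential equations \cite{M}. What keeps our dimension low is that one binomial coefficient both counts binary digits and forces the base of the code to be a power of two. In Section~\ref{ode} we realize this binomial coefficient as a residue of a differential system (Theorem~\ref{solutions}), in such a way that the factors which test integrality cancel from the residue.

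Our results leave the dimensions two to five untouched, they do not address first integrals, and the singularities of our foliations are not isolated. In Section~\ref{three} we observe that an algorithm in dimension three would already make Faltings' theorem effective for hyperelliptic curves.

\section{Preliminary results and a translation from differential equations to geometry}

In this section we fix the terminology and reduce the construction of vector fields to the construction of differential systems. Curves are taken over $\C$, and $\N$ contains $0$.

As in \cite{E,CHPSU}, a \emph{vector field of degree $m$} on $\PP^n$ is given by a derivation $\eta=\sum_{i=0}^n a_i\,\partial/\partial x_i$, where the $a_i$ are forms of degree $m$. Its \emph{singular locus} is defined by the $2\times 2$ minors of the matrix with rows $(x_0,\dots,x_n)$ and $(a_0,\dots,a_n)$. We call $\eta$ a \emph{foliation} if this locus has codimension at least two. A \emph{leaf} of $\eta$ is an irreducible curve, not contained in the singular locus, whose homogeneous ideal is preserved by $\eta$.

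Suppose that $a_0=0$. Then $\eta$ induces the affine vector field $\sum_{i\ge1}a_i\,\partial/\partial x_i$ on the chart $x_0=1$. In this chart the singular locus is the zero set of that field, and a curve meeting the chart is invariant if and only if that field is tangent to it.

\begin{setting}\label{system}
Let $h\in\Z[t,x,y_1,\dots,y_r]$ and $R_1,\dots,R_r\in\Z[t,x,y_1,\dots,y_r][1/h]$. We consider integers $t$ for which $h$ does not specialize to zero. An \emph{algebraic solution} of the system
\[
y_i'=R_i(t,x,y_1,\dots,y_r),\qquad 1\le i\le r,
\]
is a tuple $\varphi$ in the algebraic closure of $\C(x)$ that satisfies $h(t,x,\varphi)\ne0$ and the equations. Its \emph{graph} is the closure in $\PP^{r+1}$ of the affine curve with generic point $(\varphi,x)$.
\end{setting}

\begin{proposition}\label{translate}
Assume Setting~\ref{system}.
\begin{enumerate}
\item There is a vector field on $\PP^{r+1}$, with coefficients in $\Z[t]$, whose leaves are exactly the graphs of the algebraic solutions.
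\item If $R_1=0$, there is a foliation on $\PP^{r+2}$, with coefficients in $\Z[t]$, whose leaves are exactly these graphs, placed in a hyperplane.
\end{enumerate}
In both cases the degree does not depend on $t$.
\end{proposition}

\begin{proof}
(a) Choose $e\ge1$ so that every $h^eR_i$ is a polynomial divisible by $h$. Then
\[
\xi=h^e\Big(\dd x+\sum_iR_i\dd{y_i}\Big)
\]
is a polynomial vector field with zero set $V(h)$. Introduce homogeneous coordinates by $y_i=x_i/x_0$ and $x=x_{r+1}/x_0$. Fix $m\ge3$ larger than the degrees of all coefficients of $\xi$. Homogenize these coefficients to forms $a_1,\dots,a_{r+1}$ of degree $m$, and put $a_0=0$. Every $a_i$ is divisible by $x_0$. Hence the singular locus of $\eta=\sum a_i\,\partial/\partial x_i$ is the union of $V(x_0)$ and the closure of $V(h)$.

On the function field of a leaf, $\xi/h^e$ induces a derivation that sends $x$ to $1$. So $x$ is not constant, this derivation is $d/dx$, and the $y_i$ form an algebraic solution. Conversely, the graph of an algebraic solution is tangent to $\xi$ and does not lie in the singular locus.

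(b) Now $a_0=a_1=0$. With a further homogeneous coordinate $s$, set
\[
\theta=s^m\dd{x_0}+s^{m-2}(x_0x_1+s^2)\dd{x_1}+\eta .
\]
This vector field has no singular point in the chart $s=1$. It leaves the hyperplane $s=0$ invariant and restricts to $\eta$ there. Thus its singular locus has codimension two, and its leaves in the hyperplane are those of $\eta$.

On a leaf meeting the chart $s=1$, the coordinate $x_1$ would be an algebraic function of $x_0$ with $dx_1/dx_0=x_0x_1+1$. The average of its conjugates would be a rational solution of the same equation. Such a solution has no finite pole, and comparing degrees shows that it is not a polynomial either. So there is no such leaf.
\end{proof}

The first two summands of $\theta$ are a standard example of a simple derivation, see \cite{N}. We will also need the following case of Hermite reduction.

\begin{lemma}\label{hermite}
Let $\alpha\in\C\setminus\Z$, let $\kappa\in\C\setminus\{0\}$, and let $G\in\C[x,x^{-1}]$. If $(1-\kappa x)^{-\alpha}G$ has residue zero at $x=0$, then it is the derivative of $(1-\kappa x)^{-\alpha}A$ for some $A\in\C[x,x^{-1}]$.
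\end{lemma}

\begin{proof}
For every $i\in\Z$ one has
\[
\big((1-\kappa x)^{1-\alpha}x^i\big)'=(1-\kappa x)^{-\alpha}\big(i\,x^{i-1}-\kappa(i+1-\alpha)\,x^i\big).
\]
The relations with $i\ge0$ remove all nonnegative powers of $x$ from $G$. Those with $i\le-1$ reduce all negative powers to $x^{-1}$. What remains is $c\,x^{-1}$, where $c$ is the residue.
\end{proof}

\section{A binomial coefficient that detects halting}\label{arith}

The goal of this section is Theorem~\ref{binom}. For $a,a'\in\N$ we write $\sigma(a)$ for the sum of the binary digits of $a$. We write $a\perp a'$ if no binary digit equals $1$ in both numbers, and $a\preceq a'$ if $a\le a'$ and $a\perp a'-a$. Thus $a\preceq a'$ says that every binary $1$ of $a$ also occurs in $a'$. Counting carries shows that
\begin{equation}\label{carry}
\sigma(a+a')\le\sigma(a)+\sigma(a'),\quad\text{with equality if and only if } a\perp a'.
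\end{equation}
We denote the $p$-adic valuation by $v_p$, and logarithms are to base $2$.

We start from Conway's arithmetic form \cite{Con} of Minsky's register machines.

\begin{lemma}\label{machine}
Let $S\subset\N$ be recursively enumerable. There are an integer $M\ge2$, a proper subset $D$ of $\{0,\dots,M-1\}$, and $\alpha_i,\beta_i\in\N$ for $i\in D$, such that the partial map
\[
f(Mk+i)=\alpha_ik+\beta_i\qquad(k\in\N,\ i\in D)
\]
has the following properties.
\begin{enumerate}
\item The domain of $f$ contains all powers of $2$, and $f(n)>n$ on this domain.
\item The orbit of $2^j$ leaves the domain of $f$ if and only if $j\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Chapter 11]{Min} there is a register machine that, started with $j$ in its first register and $0$ in the others, halts if and only if $j\in S$. Number its states $0,\dots,s$, where $0$ is the initial state and $s\ge1$ is the only halting state. Each step increments a register, or tests a register for zero and decrements it if possible, and then selects the next state.

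Choose distinct primes $p_1=2,p_2,\dots,p_k,p,p'$, where $k$ is the number of registers. Let a positive integer $n$ stand for the configuration with state $v_p(n)$ and register contents $v_{p_1}(n),\dots,v_{p_k}(n)$. Put $M=p_1\cdots p_k\,p^s$, and let $D$ consist of the residues not divisible by $p^s$. The residue $i\in D$ of $n$ determines the state and the set of empty registers. Hence one step of the machine multiplies $n$ by a positive rational number $r_i$ whose denominator divides $\gcd(i,M)$. Multiplying $r_i$ by a power of $p'$, we may assume that $r_i>1$. Now take $\alpha_i=r_iM$ and $\beta_i=r_i\,i$.
\end{proof}

\begin{setting}\label{rec}
Let $S\subset\N$ be recursively enumerable and let $f$ be as in Lemma~\ref{machine}. For $j\in S$, let $T(j)\ge1$ be the number of steps after which the orbit of $2^j$ leaves the domain of $f$. Throughout, $t=2^j$ with $j\in\N$.
\end{setting}

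\begin{lemma}\label{normal}
Assume Setting~\ref{rec}. There are a polynomial $E\in\Z[t,b,z_1,\dots,z_\nu]$ and a set $\mathcal P$ of pairs $i<i'$ of indices with the following property. Consider the system
\begin{equation}\label{sysE}
E(t,b,z)=0,\qquad z_i\perp z_{i'}\ \text{ for all }(i,i')\in\mathcal P,
\end{equation}
in the unknowns $z\in\N^\nu$ and $b$ a power of $4$. It has no solution if $j\notin S$, and exactly one solution if $j\in S$. This solution satisfies $z_i\le b$ for all $i$, and $b\ge2^{T(j)}$.
\end{lemma}

\begin{proof}
Let $c$ be a power of $4$ that exceeds $M$ and all $\alpha_i+\beta_i$. We impose the following conditions on natural numbers $P,Q,I,F$ and $L_i,Y_i$ for $i\in D$:
\begin{align}
&Q=cP,\qquad Q\mid b,\qquad Q\equiv1\ (\mathrm{mod}\ 3),\qquad (Q-1)I=b-1;\label{c1}\\
&t\le F<P\le4F,\qquad (F\bmod M)\notin D;\label{c2}\\
&L_i\preceq I,\qquad \textstyle\sum_iL_i=I,\qquad Y_i\preceq(P-1)L_i;\label{c3}\\
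&\textstyle\sum_i(MY_i+iL_i)+Fb=t+Q\sum_i(\alpha_iY_i+\beta_iL_i).\label{c4}
\end{align}

Suppose they hold. By \eqref{c1}, $P$ and $Q$ are powers of $4$, we have $b=Q^T$ for some $T\ge1$, and $I=\sum_{s<T}Q^s$. Since $Q>|D|$, no carry in base $Q$ occurs in the sum $\sum L_i$. So \eqref{c3} says that there are $i_s\in D$ and $0\le k_s<P$, for $0\le s<T$, with
\[
L_i=\sum_{s:\,i_s=i}Q^s,\qquad Y_i=\sum_{s:\,i_s=i}k_sQ^s .
\]
Put $n_s=Mk_s+i_s$ for $s<T$, and $n_T=F$. Then \eqref{c4} reads
\[
\sum_{s=0}^Tn_sQ^s=t+\sum_{s=0}^{T-1}f(n_s)Q^{s+1}.
\]
By \eqref{c2} and the choice of $c$, all the numbers $n_s$, $f(n_s)$, and $t$ are smaller than $Q$. Comparing digits gives $n_0=t$ and $n_{s+1}=f(n_s)$. As $F$ is outside the domain of $f$, we conclude that $j\in S$ and $T=T(j)$. The orbit determines $F$, and $P$ is the only power of $4$ with $F<P\le4F$. Thus $b$ and all the unknowns are determined.

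Conversely, if $j\in S$, the same formulas define a solution. Here $t\le F$ and $k_s<P$ because the orbit is increasing.

It remains to bring the conditions into the form \eqref{sysE}. Introduce as further unknowns
\[
\frac bQ,\quad\frac{Q-1}3,\quad F-t,\quad P-1-F,\quad 4F-P,\quad F'=\Big\lfloor \frac FM\Big\rfloor,\quad I-L_i,\quad(P-1)L_i-Y_i .
\]
The condition on the residue of $F$ becomes $\prod_i(F-MF'-i)=0$, where $i$ runs over $\{0,\dots,M-1\}\setminus D$. Each relation $\preceq$ becomes an equation together with a relation $\perp$ between two unknowns. Everything else becomes an equation. Let $E$ be the sum of the squares of these equations. The new unknowns are determined by the old ones, and all unknowns are at most $b$.
\end{proof}

Next we pack the unknowns $z_i$ into one integer $g$ and the conditions \eqref{sysE} into one inequality.

\begin{proposition}\label{digits}
Assume Setting~\ref{rec}. There are an even integer $C\ge2$ and a polynomial $X\in\Z[t,b,g]$, and there are powers $H$ and $N$ of $B=(2tb)^C$ with fixed positive exponents, such that the following hold.
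\begin{enumerate}
\item $X\ge B$ for all integers $b\ge1$ and $g$.
\item Consider the pairs $(b,g)$, with $b$ a power of $4$ and $0\le g<H$, that satisfy $\sigma(X)\ge\log N$. There is no such pair if $j\notin S$. If $j\in S$ there is exactly one, and it has $b\ge2^{T(j)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $E=\sum_{|\gamma|\le\delta}E_\gamma(t,b)z^\gamma$ with $\delta\ge2$. Put $e_i=(\delta+1)^i$ and $\ell=\delta e_\nu$. The numbers $e\cdot\gamma$, for $|\gamma|\le\delta$, are distinct and at most $\ell$. Treating $B$ as a variable for the moment, set
\[
K=\sum_{|\gamma|\le\delta}\gamma!\,(\delta-|\gamma|)!\;E_\gamma\,B^{\ell-e\cdot\gamma}.
\]
The multinomial theorem gives
\begin{equation}\label{kappa}
K\cdot\Big(1+\sum_iz_iB^{e_i}\Big)^{\delta}=\sum_{s=0}^{2\ell}\kappa_s(t,b,z)B^s,\qquad\text{where }\kappa_\ell=\delta!\,E .
\end{equation}
Now choose the even integer $C\ge2$ so large that $B=(2tb)^C$ satisfies $B>2|\kappa_s|$ for all $s$, whenever $t,b\ge1$ and $0\le z_i<2b$. Notice that $B\ge4b$. Taking $z=0$ shows that $|K|<B^{\ell+1}$. Put $a=2\ell+\delta+1$ and
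\[
H=B^{e_\nu+1},\qquad W=K(1+g)^\delta+\frac B2\sum_{s=0}^{2\ell}B^s+B^a .
\]
Let $(U_k,V_k)$, for $0\le k<r$, be a list of the following pairs of polynomials in $\Z[t,b,g]$:
\[
\Big(g,\ H-1-(2b-1)\sum_iB^{e_i}\Big),\qquad
\Big(W,\ \big(\tfrac B2-1\big)B^\ell\Big),\qquad
\big(g,\ B^{e_{i'}-e_i}g\big)\ \text{ for }(i,i')\in\mathcal P .
\]

Assume that $b$ is a power of $4$ and $0\le g<H$. Then $B$ is a power of $2$. Since $|K|(1+g)^\delta<B^a$, all $U_k$ and $V_k$ lie in $[0,B^{a+1})$. We interpret the conditions $U_k\perp V_k$.

The first condition says that $g=\sum z_iB^{e_i}$ with $0\le z_i<2b$. Suppose that it holds. By \eqref{kappa}, the digit of $W$ at $B^\ell$ is then $\delta!\,E+B/2$, which lies strictly between $0$ and $B$. So the second condition says that $E=0$. For $i\neq i'$, the equation $e_h+e_{i'}=e_{h'}+e_i$ forces $(h,h')=(i,i')$. So the remaining conditions say that $z_i\perp z_{i'}$. By Lemma~\ref{normal}, the conditions $U_k\perp V_k$ therefore hold simultaneously for no pair $(b,g)$ if $j\notin S$, and for exactly one pair if $j\in S$. That pair has $b\ge2^{T(j)}$.

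Finally put $N_0=B^{a+2}$, $N_1=N_0^{6r}$, $N=N_0^{8r}$, and
\begin{align*}
X_0&=\sum_{k=0}^{r-1}N_0^{3k}\Big((N_0-1-U_k)+N_0(N_0-1-V_k)+N_0^2(U_k+V_k)\Big),\\
X&=X_0+N_1(N_1-1-X_0^2)+N_1^2X_0^2 .
\end{align*}
For all integers $b\ge1$ and $g$ we have
\[
X=X_0+(N_1^2-N_1)X_0^2+N_1(N_1-1)\ge N_1(N_1-1)\ge B,
\]
which proves (a). If $b$ is a power of $4$ and $0\le g<H$, then the two definitions are expansions in base $N_0$ and in base $N_1$, respectively. Hence
\[
\sigma(X)=\sigma(X_0)+\log N_1=\log N-\sum_k\big(\sigma(U_k)+\sigma(V_k)-\sigma(U_k+V_k)\big).
\]
By \eqref{carry}, this is at least $\log N$ if and only if $U_k\perp V_k$ for all $k$. This proves (b).
\end{proof}

We now substitute $b=(3y+1)^2$ and regard $B,H,N,X$ as elements of $\Z[t,y,g]$. We also define
\[
\lambda=2BX\,g\,(H-1-g),\qquad \Theta=\frac{2^X}{X!}\prod_{i=0}^{X-1}(1+iB)=(-2B)^X\binom{-1/B}{X}.
\]
For $y,g\in\Z$ we have $X\ge B\ge4$, so $\Theta$ is a positive rational number. It is the coefficient of $x^X$ in $(1-2Bx)^{-1/B}$.

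\begin{theorem}\label{binom}
Assume Setting~\ref{rec}. Consider the pairs $(y,g)\in\Z^2$ for which
\[
q=\frac{3^\lambda\,\Theta}{N}
\]
is an integer. There is no such pair if $j\notin S$, and there is exactly one if $j\in S$. For this pair, $g$, $q$, and $\lambda$ are nonnegative and $X\ge2^{T(j)}$.
\end{theorem}

\begin{proof}
Let $y,g\in\Z$. Then $B$ is even and prime to $3$. If a prime $p$ does not divide $B$, then $-1/B$ is a $p$-adic integer, so $v_p(\Theta)\ge0$. If $p$ divides $B$, then all factors $1+iB$ are prime to $p$. Together with Legendre's formula $v_2(X!)=X-\sigma(X)$, this gives
\[
v_2(\Theta)=\sigma(X),\qquad v_p(\Theta)=-v_p(X!)\ \text{ for odd }p\mid B .
\]
It follows that $B^X\Theta$ is a positive integer. It is at most $(2B^2)^X$, which is less than $3^{2BX}$. Therefore $v_3(\Theta)<2BX$.

Suppose that $q\in\Z$. An odd prime $p$ dividing $B$ would be different from $3$ and would satisfy $v_p(q)\le-v_p(N)<0$. So $B$ is a power of $2$, and the square $b$ is a power of $4$. If $g<0$ or $g\ge H$, then $\lambda\le-2BX$ and $v_3(q)<0$. So $0\le g<H$. Finally $0\le v_2(q)=\sigma(X)-\log N$.

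Conversely, suppose that $b$ is a power of $4$, that $0\le g<H$, and that $\sigma(X)\ge\log N$. Then $\lambda\ge0$, and the same computations show that $q$ is a positive integer.

The equation $(3y+1)^2=4^k$ has exactly one integer solution, given by $3y+1=(-2)^k$. The theorem now follows from Proposition~\ref{digits} and the inequalities $X\ge B\ge b$.
\end{proof}

\section{Algebraic solutions of a system of five equations}\label{ode}

In this section we write down a differential system whose algebraic solutions correspond to the pair in Theorem~\ref{binom}. Three of its unknowns are constants. The fourth has these constants among its exponents, and the fifth imposes two residue conditions.

\begin{setting}\label{five}
In addition to Setting~\ref{rec}, let $B,N,X,\lambda\in\Z[t,y,g]$ be as in Theorem~\ref{binom}. Put
\[
\rho_i=1+i\,x(1-x)\quad(1\le i\le4),\qquad\rho_5=1+2x .
\]
These polynomials are squarefree and pairwise coprime. They all take the value $1$ at $x=0$ and at $x=1$, except that $\rho_5(1)=3$. Set
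\[
(k_1,\dots,k_5)=(y^2,\ y^2+y,\ g,\ q,\ \lambda),\qquad\Lambda=\sum_{i=1}^5k_i\frac{\rho_i'}{\rho_i}.
\]
We consider the following system in the unknown functions $y,g,q,u,w$ of $x$:
\begin{equation}\label{Sigma}
\begin{aligned}
y'&=g'=q'=0,\\
u'&=\Big(\frac Xx+\Lambda\Big)u,\\
w'&=-\Big(\frac2{1-2Bx}+\Lambda\Big)w+\frac{u-1}{x-1}+\frac1x\Big(\frac1u-Nq\Big).
\end{aligned}
\end{equation}
It has the form of Setting~\ref{system}, with $h=x(x-1)(1-2Bx)\rho_1\cdots\rho_5\,u$.
\end{setting}

\begin{theorem}\label{solutions}
Assume Setting~\ref{five}. If $j\notin S$, then \eqref{Sigma} has no algebraic solution. If $j\in S$, let $y,g,q$ be the integers of Theorem~\ref{binom}, and write $\Phi=\prod\rho_i^{k_i}$ and $\tau=(1-2Bx)^{1/B}$. Then $\Phi$ is a polynomial, and the algebraic solutions of \eqref{Sigma} consist of these constants together with
\[
u=3^{-\lambda}x^X\Phi,\qquad w=\frac{A+c\,\tau}{\Phi}\qquad(c\in\C).
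\]
Here $A$ is a fixed Laurent polynomial with a pole of order $X$ at $x=0$.
\end{theorem}

\begin{proof}
Consider an algebraic solution. Then $y,g,q$ are complex numbers and $u\ne0$. The residue of $u'/u$ at a root of $\rho_i$ is $k_i$. It equals the order of a Puiseux expansion of $u$, so it is rational. In particular $y=k_2-k_1\in\Q$. Since $C$ is even, $B$ is the square of a rational number, and hence $2B\ne1$.

The equation
\[
\frac{\psi'}{\psi}=\frac2{1-2Bx}+\Lambda
\]
is therefore regular at $x=0$ and at $x=1$. For any nonzero local solution $\psi$, the last equation of \eqref{Sigma} is equivalent to
\begin{equation}\label{exact}
(\psi w)'=\psi\,\Big(\frac{u-1}{x-1}+\frac1{xu}-\frac{Nq}x\Big).
\end{equation}
At either point, $\psi w$ is a Puiseux series for every branch of $w$. The derivative of a Puiseux series has no term of exponent $-1$. So the right hand side of \eqref{exact} has residue zero at both points, on every branch.

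First consider $x=1$. Every branch of $u$ is holomorphic and nonzero there, and the residue is $\psi(1)(u(1)-1)$. Thus every branch satisfies $u(1)=1$. The branches solve the same first order linear equation, so they coincide and $u$ is a rational function. It follows that the $k_i$ are integers, and hence so are $y$, $g$, and $q$. Now $\Phi=\prod\rho_i^{k_i}$ is a rational function with $\Phi(0)=1$ and $\Phi(1)=3^\lambda$, and $u=3^{-\lambda}x^X\Phi$.

Next consider $x=0$. We have $X\ge B\ge4$, and we may take $\psi=(1-2Bx)^{-1/B}\Phi$. The factor $\Phi$ cancels in $\psi/u$, so the right hand side of \eqref{exact} equals $(1-2Bx)^{-1/B}G$, where
\[
G=\Phi\,\frac{u-1}{x-1}+\frac{3^\lambda}{x^{X+1}}-\frac{Nq\,\Phi}x .
\]
Its residue at $x=0$ is $3^\lambda\Theta-Nq$. Therefore $3^\lambda\Theta/N$ is the integer $q$. By Theorem~\ref{binom}, $j\in S$ and $y,g,q$ are the integers described there.

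Conversely, take these integers. All $k_i$ are nonnegative, so $\Phi$ and $u=3^{-\lambda}x^X\Phi$ are polynomials. As $u(1)=1$, the function $G$ is a Laurent polynomial. The residue $3^\lambda\Theta-Nq$ vanishes and $1/B\notin\Z$. So Lemma~\ref{hermite} provides a Laurent polynomial $A$ for which $w=A/\Phi$ solves \eqref{exact}. Since $G$ has a pole of order $X+1$ at $x=0$, the pole of $A$ has order $X$. The other solutions of \eqref{exact} differ from this one by constant multiples of $1/\psi=\tau/\Phi$.
\end{proof}

One further equation isolates the solution with $c=0$, and a change of coordinates makes its graph smooth.

\begin{proposition}\label{unique}
Assume Setting~\ref{five}. Add to \eqref{Sigma} the equation
\[
v'=-(1+\Lambda)v+u^2w,
\]
and replace the unknowns $v,w$ by $v^*=uv$ and $w^*=u(w+xv)$. The resulting system has the form of Setting~\ref{system}, with the same $h$. It has no algebraic solution if $j\notin S$. If $j\in S$, it has exactly one, and its graph is a smooth rational curve in $\PP^7$.
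\end{proposition}

\begin{proof}
The change of unknowns is invertible once $u$ is inverted, and $u$ divides $h$. This gives the first claim. By Theorem~\ref{solutions} we may assume that $j\in S$, that $u=3^{-\lambda}x^X\Phi$, and that $w=(A+c\tau)/\Phi$. In terms of $V=\Phi v$, the new equation reads
\[
V'+V=u^2A+c\,u^2\tau .
\]
The function $u^2A$ is a nonzero polynomial. So there is a unique polynomial $V_0$ with $V_0'+V_0=u^2A$, and it has the same degree as $u^2A$. The difference $Z=V-V_0$ satisfies $Z'+Z=c\,u^2\tau$. We claim that $Z$ can be algebraic only if $c=0$ and $Z=0$.

The equation $Z'+Z=0$ has no nonzero algebraic solution. This settles the case $c=0$. It also shows that an algebraic $Z$ is determined by $c\tau$. Suppose that $c\ne0$ and that $Z$ is algebraic. An automorphism over $\C(x)$ that multiplies $\tau$ by a root of unity must multiply $Z$ by the same root of unity. Hence $Z/\tau$ is a rational function. It has no finite pole other than possibly $x_*=1/(2B)$, because $Z'+Z$ has none. If its order at $x_*$ is $k$, then $Z'+Z$ has order $k-1+1/B$ there. This order is at least $1/B$, so $k\ge1$. Thus $Z/\tau$ is a polynomial vanishing at $x_*$. Taking the branch of $\tau$ that is positive for real $x<x_*$, we obtain
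\[
0=\big[e^xZ\big]_{-\infty}^{x_*}=c\int_{-\infty}^{x_*}e^xu^2\tau\,dx .
\]
The integral is positive, a contradiction. This proves the claim, and with it existence and uniqueness.

For the unique solution, the functions
\[
u,\qquad uw=3^{-\lambda}x^XA,\qquad v^*=3^{-\lambda}x^XV_0,\qquad w^*=uw+xv^*
\]
are polynomials. So the affine part of the graph is isomorphic to the $x$-line. Moreover
\[
\deg v^*=2\deg u+\deg(uw),
\]
which exceeds the degrees of $x$, $u$, and $uw$. Hence $\deg w^*=\deg v^*+1$, and $w^*$ is the coordinate of largest degree. The graph has a single branch at infinity, and there the affine coordinate $v^*/w^*$ vanishes to order one. Therefore the graph is the image of a closed embedding of $\PP^1$.
\end{proof}

\section{Undecidability and lower bounds on the degrees of leaves}

We now combine the previous sections to prove \eqref{intro1} and \eqref{intro2}.

\begin{theorem}[The main theorem]\label{main}
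Let $S\subset\N$ be recursively enumerable, let $T$ be as in Setting~\ref{rec}, and let $n\ge6$. There is a vector field $\eta_t$ on $\PP^n$, with coefficients in $\Z[t]$ and of degree independent of $t$, such that the following hold for every $t=2^j$.
\begin{enumerate}
\item $\eta_t$ has a leaf if and only if $j\in S$.
\item The leaves of $\eta_t$ are rational curves. Their degrees are bounded above, and each is at least $2^{T(j)}$.
\end{enumerate}
If $n\ge7$, one can achieve in addition either of the following properties. If $n\ge8$, one can achieve both.
\begin{enumerate}\setcounter{enumi}{2}
\item $\eta_t$ is a foliation.
\item $\eta_t$ has at most one leaf, and this leaf is smooth.
\end{enumerate}
\end{theorem}

\begin{proof}
For $n=6$ we apply Proposition~\ref{translate}(a) to the system \eqref{Sigma}. Part (a) follows from Theorem~\ref{solutions}. On each leaf, all coordinates are rational functions of $\tau$, of degrees bounded independently of $c$. So the leaves are rational curves of bounded degree. A general hyperplane $u=\text{constant}$ meets a leaf in at least $\deg u$ points, and $\deg u\ge X\ge2^{T(j)}$ by Theorem~\ref{binom}. This proves (b).

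The system \eqref{Sigma} contains the equation $y'=0$. So Proposition~\ref{translate}(b) applies to it and gives (a), (b), (c) for $n=7$. The system of Proposition~\ref{unique} has the same function $u$. Applying the two parts of Proposition~\ref{translate} to it gives (a), (b), (d) for $n=7$, and all four properties for $n=8$.

For larger $n$, first add equations of the form $z'=z$ to the system. Their only algebraic solution is $z=0$, so they merely place the graphs in a linear subspace.
\end{proof}

In the corollaries we take $S$ to be recursively enumerable but not recursive.

\begin{corollary}\label{undec}
No algorithm decides any of the following questions.
\begin{enumerate}
\item For fixed $n\ge6$: does a given vector field on $\PP^n$, defined over $\Q$, have a leaf?
\item For fixed $n\ge7$: does a given foliation on $\PP^n$, defined over $\Q$, have a leaf?
\item Does a given system $y_i'=R_i(x,y_1,\dots,y_5)$, with $1\le i\le5$ and $R_i\in\Q(x,y_1,\dots,y_5)$, have an algebraic solution? The same holds for rational solutions.
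\end{enumerate}
In each case the input may be restricted to a single one-parameter family of fixed degree.
\end{corollary}

\begin{proof}
Parts (a) and (b) follow from Theorem~\ref{main}. For (c), solutions are understood not to annihilate the denominators of the $R_i$. For \eqref{Sigma} this means $u\ne0$, so Theorem~\ref{solutions} applies. The solution with $c=0$ is rational.
\end{proof}

\begin{corollary}\label{nobound}
Let $n\ge8$, and let $\beta$ be any computable function that assigns an integer to every vector field on $\PP^n$ with integer coefficients. Then there is a foliation $\eta$ on $\PP^n$ with exactly one leaf $\mathcal C$, such that $\mathcal C$ is smooth and rational and
\[
\deg\mathcal C>\beta(\eta).
\]
The degree of $\eta$ can be chosen independently of $\beta$. For $n\ge6$ there is a vector field $\eta$ whose leaves form a nonempty set of curves of bounded degree, all of degree greater than $\beta(\eta)$.
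\end{corollary}

\begin{proof}
Let $\eta_t$ be as in Theorem~\ref{main}, with properties (c) and (d) if $n\ge8$. If no $\eta_{2^j}$ were as required, then $T(j)\le\beta(\eta_{2^j})$ for all $j\in S$. We could then decide whether $j\in S$ by following the orbit of $2^j$ for $\beta(\eta_{2^j})$ steps.
\end{proof}

The curves in the first assertion have $a$-invariant $-1$. So the inequality $m\ge a(R)+2$ of \cite{CHPSU} holds for them trivially, and Corollary~\ref{nobound} shows that no effective bound on the degree can take its place.

\begin{corollary}
If {\rm ZFC} is consistent, there is a foliation on $\PP^7$ with integer coefficients that has no leaf, but for which {\rm ZFC} does not prove this.
\end{corollary}

\begin{proof}
Theorem~\ref{main} is a theorem of ZFC, and ZFC proves every true statement of the form $j\in S$. By consistency, the set of $j$ for which ZFC proves that $\eta_{2^j}$ has no leaf is contained in $\N\setminus S$. This set is recursively enumerable and $\N\setminus S$ is not, so the inclusion is strict.
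\end{proof}

\section{Vector fields in dimension three}\label{three}

We do not know the smallest dimension in which the existence of leaves is undecidable. The next result shows that in dimension three the question already contains a classical Diophantine problem.

\begin{proposition}
Suppose that an algorithm decides whether a vector field on $\PP^3$, defined over $\Q$, has a leaf. Then there is an algorithm that finds all rational points on a given curve $z^2=p(a)$, where $p\in\Z[a]$ is squarefree of degree at least five.
\end{proposition}

\begin{proof}
For a nonzero $d\in\Z[a]$, consider the system
\[
a'=0,\qquad u'=\Big(\frac ax+\frac{2p(a)}{(x-1)^2-p(a)}\Big)u,
\]
with
\[
h=x\,u\,\big((x-1)^2-p(a)\big)\,p(a)\,\big(p(a)-1\big)\,d(a).
\]
When $p(a)\ne0,1$, the function $u'/u$ has at most simple poles, at the three distinct points $0$ and $1\pm\sqrt{p(a)}$. Its residues there are $a$ and $\pm\sqrt{p(a)}$. So there is an algebraic solution if and only if the curve has a rational point with $p(a)\ne0,1$ and $d(a)\ne0$. By Proposition~\ref{translate}(a), the assumed algorithm decides whether this is the case.

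The rational points with $p(a)\in\{0,1\}$ can be listed directly. Start with $d=1$. As long as the algorithm reports a leaf, search for a corresponding rational point, record it together with its conjugate under $z\mapsto-z$, and multiply $d$ by a linear polynomial vanishing at its first coordinate. The process stops by Faltings' theorem \cite{F}, since the curve has genus at least two.
\end{proof}

\begin{thebibliography}{CHPSU}

\bibitem[B]{B} D. Boucher, \emph{About the polynomial solutions of homogeneous linear differential equations depending on parameters}, Proceedings of ISSAC 1999, ACM, 261--268.

\bibitem[CCF]{CCF} A. Campillo, M. M. Carnicer, and J. Garc\'ia de la Fuente, \emph{Invariant curves by vector fields on algebraic varieties}, J. London Math. Soc. \textbf{62} (2000), 56--70.

\bibitem[C]{C} M. M. Carnicer, \emph{The Poincar\'e problem in the nondicritical case}, Ann. of Math. \textbf{140} (1994), 289--294.

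\bibitem[CL]{CL} D. Cerveau and A. Lins Neto, \emph{Holomorphic foliations in $\mathbb{CP}(2)$ having an invariant algebraic curve}, Ann. Inst. Fourier \textbf{41} (1991), 883--903.

\bibitem[CHPSU]{CHPSU} M. Chardin, S. H. Hassanzadeh, C. Polini, A. Simis, and B. Ulrich, \emph{Bounds on the degrees of vector fields}, arXiv:2403.09870.

\bibitem[Co]{Con} J. H. Conway, \emph{Unpredictable iterations}, Proceedings of the 1972 Number Theory Conference, University of Colorado, Boulder, 49--52.

\bibitem[DL]{DL} J. Denef and L. Lipshitz, \emph{Decision problems for differential equations}, J. Symbolic Logic \textbf{54} (1989), 941--950.

\bibitem[E]{E} E. Esteves, \emph{The Castelnuovo--Mumford regularity of an integral variety of a vector field on projective space}, Math. Res. Lett. \textbf{9} (2002), 1--15.

\bibitem[EK]{EK} E. Esteves and S. Kleiman, \emph{Bounds on leaves of one-dimensional foliations}, Bull. Braz. Math. Soc. \textbf{34} (2003), 145--169.

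\bibitem[F]{F} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

\bibitem[J]{J} J. P. Jones, \emph{Universal Diophantine equation}, J. Symbolic Logic \textbf{47} (1982), 549--571.

\bibitem[JM]{JM} J. P. Jones and Yu. V. Matiyasevich, \emph{Register machine proof of the theorem on exponential Diophantine representation of enumerable sets}, J. Symbolic Logic \textbf{49} (1984), 818--829.

\bibitem[LN]{LN} A. Lins Neto, \emph{Some examples for the Poincar\'e and Painlev\'e problems}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002), 231--266.

\bibitem[Ma]{M} Yu. V. Matiyasevich, \emph{Existence of noneffectivizable estimates in the theory of exponential Diophantine equations}, J. Soviet Math. \textbf{8} (1977), 299--311.

\bibitem[Mi]{Min} M. L. Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

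\bibitem[N]{N} A. Nowicki, \emph{Polynomial derivations and their rings of constants}, N. Copernicus University Press, Toru\'n, 1994.

\bibitem[O]{OAI} OpenAI, \emph{Hilbert's tenth problem over the rational numbers}, preprint, 2026, github.com/openai/math.

\bibitem[Pe]{Per} J. V. Pereira, \emph{On the Poincar\'e problem for foliations of general type}, Math. Ann. \textbf{323} (2002), 217--226.

\bibitem[PS]{PS} J. V. Pereira and R. Svaldi, \emph{Effective algebraic integration in bounded genus}, Algebr. Geom. \textbf{6} (2019), 454--485.

\bibitem[Po]{P} H. Poincar\'e, \emph{Sur l'int\'egration alg\'ebrique des \'equations diff\'erentielles du premier ordre et du premier degr\'e}, Rend. Circ. Mat. Palermo \textbf{5} (1891), 161--191.

\bibitem[So]{S} M. G. Soares, \emph{Projective varieties invariant by one-dimensional foliations}, Ann. of Math. \textbf{152} (2000), 369--382.

\bibitem[Su]{Sun} Z.-W. Sun, \emph{27 unknowns for Hilbert's tenth problem over the rationals}, arXiv:2610.20691.

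\end{thebibliography}

\end{document}
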